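\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\EE}{{\mathbf E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\n}{{\mathbf n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\proof}{\noindent{\it Proof.} }
\newcommand{\qed}{\quad$\square$\vspace{2mm}}
\begin{document}

\begin{center}{\Large\bf Reversible Kawasaki dynamics\\ with non-Gibbsian invariant measures}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

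{\small
\begin{center}{\bf Abstract}\end{center}
\noindent We show that an invariant measure of a reversible Kawasaki dynamics need not be symmetrizing. For each $d\ge3$, we construct a multi-component Kawasaki dynamics on $\Z^d$ that has an invariant measure which is not a canonical Gibbs measure. The spin space is finite, and the rates are strictly positive, translation invariant, of finite range, and in detailed balance with a finite-range Hamiltonian. Thus, the Holley--Stroock theorem on invariant measures in dimensions one and two has no general counterpart for conservative dynamics in higher dimensions. The measure is obtained by transferring to a particle system the failure of the Liouville theorem for elliptic systems.
}

\section{Introduction}

A Kawasaki dynamics on a lattice lets the spins at two nearby sites change places. Its generator has the form
\begin{equation}\label{gen}
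(Lf)(\zeta)=\sum_e c_e(\zeta)\big(f(\zeta^e)-f(\zeta)\big),
\end{equation}
where $e$ runs over the admissible pairs of sites and $\zeta^e$ is the configuration $\zeta$ after the exchange at $e$. If the rates $c_e$ are in detailed balance with a Hamiltonian $H$, then each Gibbs measure of $H$ is symmetrizing, and therefore invariant. Kondratiev, Lytvynov and R\"ockner \cite{KLR} constructed the corresponding equilibrium dynamics for particles hopping in a continuum. They stressed that Gibbs measures of all activities are symmetrizing for one and the same dynamics, and for this reason pointed to its hydrodynamic behavior as a subject for study.

The idea of local equilibrium rests on the converse question, which arises on the lattice and in the continuum alike: {\it is every invariant measure symmetrizing?} On the lattice, the symmetrizing measures are the canonical Gibbs measures \cite{Ge}. So one asks whether a reversible system, driven by no field and coupled to no reservoir, can remain out of equilibrium forever.

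Holley \cite{H} proved that a translation invariant measure which is invariant for a stochastic Ising model is Gibbsian, and Georgii \cite{Ge} obtained the analogous result for exchange dynamics. Holley and Stroock \cite{HS} removed the assumption of translation invariance in dimensions $d\le2$. Their method was later applied to lattice gases \cite{V}, to gradient diffusions \cite{F82}, and to more general reversible systems \cite{JK}. For the symmetric exclusion process on $\Z^d$, duality gives a positive answer in every dimension \cite[Chap.~VIII]{Li}. For general reversible dynamics in $d\ge3$ the question has remained open, cf.\ \cite[Chap.~IV]{Li}. To our knowledge, no counterexample with a finite spin space and positive, translation invariant, finite-range rates has been known.

This paper gives such a counterexample among the Kawasaki dynamics. We prove the following (Theorem~\ref{main}).

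\medskip
{\it For each $d\ge3$, there exists a multi-component Kawasaki dynamics on $\Z^d$, with finitely many spin values and with strictly positive, translation invariant, finite-range rates satisfying detailed balance, which has an invariant measure that is not symmetrizing.}
\medskip

Let us explain the mechanism. In a stationary state, the free energy dissipated in a ball of radius $r$ must enter through its boundary. For $d\le2$ this forces the dissipation to vanish, while for $d\ge3$ it permits a dissipation of order $r^{d-2}$. This is the order of the Dirichlet integral of the function $x/|x|$. A bounded entire solution of a scalar elliptic equation in divergence form is constant. However, by the examples of De Giorgi \cite{DG} and Giusti and Miranda \cite{GM}, the function $x/|x|$ solves an elliptic {\it system}. We build a dynamics whose mean densities follow such a solution on all large scales.

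The material is arranged as follows. In Section~\ref{s2}, we fix the class of dynamics. We also show that the direction $x/|x|$ can be stored, up to a small error, in a Gibbs measure of a translation invariant Hamiltonian.

In Section~\ref{s3}, we consider the cross-diffusion system which describes the exchange of $d+1$ colors. We choose its coefficients so that it has a stationary solution depending only on $x/|x|$, and so that this solution attracts nearby solutions under magnification at the origin.

In Section~\ref{s4}, we prove that the particle system inherits this stability from a scale $r$ to the scale $r/K$, except with probability of order $1/r$. The main tool is a local entropy estimate, in the spirit of \cite{HS,F90}, which survives conditioning on unlikely events.

Finally, in Section~\ref{s5}, we sum these probabilities over the scales and obtain the invariant measure.

Two remarks on the scope of the result are in order. The example lives on the lattice, and it uses several conserved quantities in an essential way. It does not settle the question for the stochastic Ising model, for a gas with a single kind of particles, or for the continuum dynamics of \cite{KLR}. It does show that reversibility, positivity, finite range and translation invariance of the rates are not enough for a positive answer.

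\section{Gibbs measures on layered lattices}\label{s2}

Let $d\ge3$. Let $I$ be a finite set, whose elements we call layers, and let $S_i$, $i\in I$, be finite sets of spin values. The configuration space is
$$\Sigma:=\prod_{(x,i)\in\Z^d\times I}S_i.$$
We fix a locally finite, translation invariant, simple graph on $\Z^d\times I$. Its edges may only join layers with the same spin set, and its connected components must be unions of whole layers. Spins are exchanged along the edges $e$, so the number of spins of each value in each component is conserved.

Let $H$ be a translation invariant Hamiltonian of finite range. We speak of a {\it reversible Kawasaki dynamics} if the rates in \eqref{gen} satisfy the following conditions.

\begin{description}
\item[(P)] ({\it Positivity}) $c_e(\zeta)>0$ for all $e$ and $\zeta$.
\item[(F)] ({\it Finite range}) Each $c_e$ depends on finitely many spins, and the family $(c_e)$ is translation invariant.
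\item[(B)] ({\it Detailed balance}) $c_e(\zeta)=c_e(\zeta^e)\exp[H(\zeta)-H(\zeta^e)]$.
\end{description}

The closure of \eqref{gen}, defined on cylinder functions, generates a Feller semigroup $(P_t)$, see \cite[Chap.~I]{Li}. A probability measure $\mu$ is called symmetrizing if $\int fLg\,d\mu=\int gLf\,d\mu$ for all cylinder functions $f,g$. By (B), all Gibbs measures and all canonical Gibbs measures of $H$ are symmetrizing. Symmetrizing measures are invariant.

\begin{lem}\label{exch}
Let $\mu$ be symmetrizing, and let $e$ be an edge such that $c_e(\zeta^e)=c_e(\zeta)$ for all $\zeta$. Then $\mu$ is invariant under $\zeta\mapsto\zeta^e$.
\end{lem}

\proof Let $\Lambda$ be a finite set containing the ends of $e$ and the sites on which $c_e$ depends. Take $\zeta$ with $\zeta^e\ne\zeta$, and let $f$ and $g$ be the indicators of agreement on $\Lambda$ with $\zeta$ and with $\zeta^e$, respectively. Only the exchange $e$ leads from one of these events to the other. Hence $c_e(\zeta)\int f\,d\mu=c_e(\zeta^e)\int g\,d\mu$, and (P) gives the claim.\qed

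We write $\Sp$ for the unit sphere in $\R^d$, $\hat\xi:=\xi/|\xi|$, $\|\cdot\|$ for the maximum norm, and $[\xi]$ for the coordinatewise integer part. Further, $B_\theta$ is the Euclidean ball of radius $\theta$ about the origin, and $Q_\theta:=(-\theta^2,0)\times B_\theta$.

A {\it direction field} is a map $\omega:[0,\infty)\times\Z^d\to\Sp$ such that each $\omega(\cdot,x)$ is right continuous and piecewise constant. For $r\in\N$ and $t\ge0$, we call it {\it $\delta$-accurate at $(r,t)$} if
$$\int_{Q_1}\mathbf 1_{\{t+r^2s\ge0\}}\,\big|\omega(t+r^2s,[r\xi])-\hat\xi\,\big|\,ds\,d\xi\le\delta.$$

\begin{lem}\label{ising}
For each $\delta>0$, there exist a reversible Kawasaki dynamics on $m$ layers with spins $\pm1$, a Gibbs measure $\mu_{\rm I}$ of its Hamiltonian, a map $\Omega:\{-1,1\}^m\to\Sp$, and $C<\infty$ with the following property. Let $\sigma(t)$ be the dynamics started from $\mu_{\rm I}$, and let $\sigma_x(t)\in\{-1,1\}^m$ be its spins over $x$. Then, for all $r$ and $t$, the field $\Omega(\sigma_x(\cdot))$ is $\delta$-accurate at $(r,t)$ with probability at least $1-C/r$.
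\end{lem}

\proof Fix $\delta'>0$ and put $\operatorname{sgn}0:=1$. Any two distinct points of $\Sp$ are strictly separated by a hyperplane through $0$ with an integer normal. By compactness, there exist $\mathbf h_1,\dots,\mathbf h_m\in\Z^d\setminus\{0\}$ such that two points $\omega\in\Sp$ with the same sign pattern $(\operatorname{sgn}(\mathbf h_l\cdot\omega))_{l\le m}$ are within distance $\delta'$. Let $\Omega$ assign to each pattern a direction with this pattern, if there is one, and an arbitrary direction otherwise.

Choose a basis $\mathbf b_{l,1},\dots,\mathbf b_{l,d-1}$ of the lattice $\{x\in\Z^d:\mathbf h_l\cdot x=0\}$, and set
$$H(\sigma):=-J\sum_{l=1}^m\sum_{k=1}^{d-1}\sum_{x\in\Z^d}\sigma^l_x\,\sigma^l_{x+\mathbf b_{l,k}},\qquad J>0.$$
Within each layer, we exchange the spins at nearest neighbors of $\Z^d$ with the rates $1\wedge\exp[H(\sigma)-H(\sigma^e)]$.

For $H$, the sheets $\{\mathbf h_l\cdot x=k\}$, $k\in\Z$, of the layer $l$ are mutually non-interacting Ising models on $\Z^{d-1}$. Let $\mu_{\rm I}$ be the product, over all layers and sheets, of the plus states for $k\ge0$ and the minus states for $k<0$. It is a Gibbs measure, so $\sigma(t)$ is stationary. The probability $p>0$ that $\sigma_x^l\ne\operatorname{sgn}(\mathbf h_l\cdot x)$ does not depend on $x$ and $l$. Since $d-1\ge2$, the Peierls argument gives $p\to0$ as $J\to\infty$.

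Consider the fraction of such wrong spins of the layer $l$ in the box $\|x\|\le r$. The sheets are independent and each has at most $(2r+1)^{d-1}$ sites in the box. So this fraction has variance at most $1/(2r+1)$, and by stationarity the same is true of its average over a time interval of length $r^2$. Hence, with probability at least $1-m/(p^2r)$, all $m$ time averages are at most $2p$. If no spin over $x\ne0$ is wrong, then $|\Omega(\sigma_x)-\hat x|\le\delta'$. On the above event, the integral defining the accuracy is therefore at most $|B_1|\delta'+4\cdot3^dmp+o(1)$ as $r\to\infty$. It remains to choose $\delta'$, then $J$, and to enlarge $C$ so as to cover small $r$.\qed

\section{A cross-diffusion system}\label{s3}

Put $q:=d+1$. Let $\Delta\subset\R^q$ be the simplex of probability vectors, and let $o:=(1/q,\dots,1/q)$. Gradients of $\Delta$-valued functions take values in
$$E:=\Big\{y=(y_1,\dots,y_q)\in(\R^d)^q:\ \sum_\alpha y_\alpha=0\Big\},\qquad y:y':=\sum_\alpha y_\alpha\cdot y'_\alpha.$$
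For $v\in\R^q$ with zero sum and $\omega\in\R^d$, we write $v\otimes\omega:=(v_\alpha\omega)_\alpha\in E$.

By a {\it family} we mean a collection $a=(a_{\alpha\beta})_{\alpha\ne\beta}$ of symmetric $d\times d$ matrices with $a_{\alpha\beta}=a_{\beta\alpha}$. It is called positive if all these matrices are positive definite. For $u\in\Delta$, we define a linear map $F(a,u)$ on $E$ by
$$(F(a,u)y)_\alpha:=\sum_{\beta\ne\alpha}a_{\alpha\beta}(u_\beta y_\alpha-u_\alpha y_\beta).$$
Systems with fluxes of this form are known as models of exchange between several species, see e.g.\ \cite{BE}. If $\mathbb I$ denotes the family of identity matrices, then $F(\mathbb I,u)y=y$. Furthermore,
\begin{equation}\label{quad}
y':F(a,o)y=\frac1q\sum_{\alpha<\beta}(y'_\alpha-y'_\beta)\cdot a_{\alpha\beta}(y_\alpha-y_\beta),
\end{equation}
so $F(a,o)$ is positive definite on $E$ for each positive $a$.

Let $\n_1,\dots,\n_q\in\R^d$ be the vertices of a regular simplex, normalized by $\sum_\alpha\n_\alpha=0$ and $\sum_\alpha(\n_\alpha\cdot\xi)^2=|\xi|^2$. For a small $\gamma>0$ and $\omega\in\Sp$, we set
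\begin{gather*}
U_\alpha(\xi):=\frac1q+\gamma\,\n_\alpha\cdot\hat\xi\quad(\xi\ne0),\qquad U(0):=o,\\
p_\alpha(\omega):=\n_\alpha-(\n_\alpha\cdot\omega)\omega,\qquad
j_\alpha(\omega):=(d-2)\n_\alpha+(\n_\alpha\cdot\omega)\omega.
\end{gather*}
Then $|U-o|=\gamma$ away from $0$, and $U\in H^1(B_1)$. A direct computation gives
\begin{equation}\label{pj}
\nabla U=\gamma\,\frac{p(\hat\xi)}{|\xi|},\qquad
\nabla\cdot\frac{j_\alpha(\hat\xi)}{|\xi|}=0,\qquad j(\omega):p(\omega)=(d-2)(d-1)>0.
\end{equation}
The second identity holds in the sense of distributions on all of $\R^d$.

We look for coefficients which turn the gradient $p$ into the divergence-free flux $j$. For unrestricted elliptic systems this device is used in \cite{So}. The restriction to the maps $F(a,u)$ is handled by the elementary rigidity of parallel redrawings, cf.\ \cite{W}. We write $T_{\omega,u}a:=F(a,u)p(\omega)$. Whenever this linear map from families to $E$ is onto, $T^+_{\omega,u}$ denotes its right inverse $T^*(TT^*)^{-1}$.

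\begin{lem}\label{alg}
For each $\omega\in\Sp$, the map $T_{\omega,o}$ is onto $E$. There exists a positive family $a^0(\omega)$, continuous in $\omega$, such that $T_{\omega,o}a^0(\omega)=j(\omega)$.
\end{lem}

\proof Fix $\omega$, and suppose that $y\in E$ satisfies $y:T_{\omega,o}a\ge0$ for all positive $a$. We claim that $y=tp$ for some $t\ge0$.

In \eqref{quad}, let one of the matrices tend to $z\otimes z$, $z\in\R^d$, and the others to zero. We get $((y_\alpha-y_\beta)\cdot z)((p_\alpha-p_\beta)\cdot z)\ge0$ for all $z$. If $p_\alpha\ne p_\beta$, it follows that $y_\alpha-y_\beta=t_{\alpha\beta}(p_\alpha-p_\beta)$ with $t_{\alpha\beta}\ge0$. The three numbers $t_{\alpha\beta}$ of a non-degenerate triangle coincide, as one sees by adding the three relations. The points $p_\alpha$ sum to zero and span $\omega^\perp$, which has dimension at least two. So some three of them form a non-degenerate triangle, with common value $t$. Every other point forms a non-degenerate triangle with one of its sides. Hence $y_\alpha-tp_\alpha$ does not depend on $\alpha$. Its sum over $\alpha$ vanishes, which proves the claim.

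Applying the claim to $y$ and $-y$, we see that no $y\ne0$ is orthogonal to the range of $T_{\omega,o}$. Thus, this map is onto, and the image of the positive families is an open convex cone. If $j$ were outside this cone, there would exist $y\ne0$ as in the claim with $y:j\le0$. This contradicts \eqref{pj}.

Finally, let $a$ be a positive solution at $\omega_0$. Then $a+T^+_{\omega,o}(j(\omega)-T_{\omega,o}a)$ is a continuous positive solution for $\omega$ near $\omega_0$. A partition of unity completes the proof.\qed

By Lemma~\ref{alg} and compactness, there exist $\delta_1\in(0,1/q)$ and $\lambda\in(0,1]$, depending only on $d$, with the following property. For $\omega\in\Sp$, $|u-o|\le2\delta_1$, and $g\in E$ with $|g|\le\delta_1$, the family
$$\tilde a(\omega,u,g):=a^0(\omega)+T^+_{\omega,u}\big(j(\omega)+g-T_{\omega,u}a^0(\omega)\big)$$
is well defined and positive, and $y:F(\tilde a,u)y\ge\lambda|y|^2$ on $E$. By construction, $F(\tilde a,u)p(\omega)=j(\omega)+g$.

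We use the free parameter $g$ to produce a drift which sweeps perturbations away from the origin. Let $\gamma\le\delta_1/2$, $b>0$, and $\delta_2:=\gamma\delta_1/b$. For $v\in\R^q$, put
$$\Phi(v):=\begin{cases}|v|^2/2,&|v|\le\delta_2,\\ \delta_2|v|-\delta_2^2/2,&|v|>\delta_2,\end{cases}
\qquad g(\omega,u):=-\frac b\gamma\,\Phi'(u-U(\omega))\otimes\omega,$$
so that $|g|\le\delta_1$. Let $\chi:\Delta\to[0,1]$ be continuous, equal to $1$ for $|u-o|\le\delta_1$ and to $0$ for $|u-o|\ge2\delta_1$. We define
$$a(\omega,u):=\chi(u)\,\tilde a(\omega,u,g(\omega,u))+(1-\chi(u))\,\mathbb I,\qquad \A(\omega,u):=F(a(\omega,u),u).$$
The family $a(\omega,u)$ is positive and continuous on $\Sp\times\Delta$. We have $y:\A y\ge\lambda|y|^2$, and $\A$ is bounded by a constant depending only on $d$. Moreover, with $v:=u-U(\xi)$,
\begin{equation}\label{flux}
\A(\hat\xi,u)\nabla U=\frac1{|\xi|}\big(\gamma j(\hat\xi)-b\,\Phi'(v)\otimes\hat\xi+{\cal R}\big),\qquad |{\cal R}|\le C_1\gamma|v|,
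\end{equation}
where $C_1$ depends only on $d$. Indeed, ${\cal R}=\gamma(1-\chi)(p-j-g)$, which vanishes unless $|v|\ge\delta_1/2$.

By a {\it weak solution} we mean a function $u:Q_1\to\Delta$ such that $\nabla u\in L^2(Q_1)$ and
\begin{equation}\label{pde}
\partial_su=\nabla\cdot\big(\A(\hat\xi,u)\nabla u\big)
\end{equation}
in the sense of distributions. By \eqref{pj} and \eqref{flux}, $U$ is a stationary weak solution. For any measurable $u:Q_1\to\Delta$ and $K\ge1$, we set
$$D(u):=\frac1{|Q_1|}\int_{Q_1}|u-U|^2\,ds\,d\xi,\qquad u^K(s,\xi):=u(s/K^2,\xi/K).$$

\begin{prop}\label{stab}
One can choose $\gamma$, $b$, an integer $K\ge2$, and $\eps\in(0,\gamma^2/2)$ in such a way that each weak solution with $D(u)\le\eps$ satisfies $D(u^K)\le\eps/2$.
\end{prop}

\proof Put $v:=u-U$. Let $\psi\ge0$ be a Lipschitz function with compact support in $(-1,0]\times B_1$, which is radial and non-increasing in $|\xi|$. Since $v\in L^2(H^1)$ and $\partial_sv\in L^2(H^{-1})$, we may test \eqref{pde} with $\psi^2v$. By \eqref{pj} and \eqref{flux},
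$$\frac12\frac d{ds}\int\psi^2|v|^2-\int\psi\,\partial_s\psi\,|v|^2
=-\int\nabla(\psi^2v):\Big(\A\nabla v-b\,\Phi'(v)\otimes\frac{\xi}{|\xi|^2}+\frac{\cal R}{|\xi|}\Big),$$
where the integrals are over $B_1$. We estimate the three terms on the right separately.

We have $\nabla(\psi^2v)=\psi(\nabla(\psi v)+v\otimes\nabla\psi)$ and $\psi\nabla v=\nabla(\psi v)-v\otimes\nabla\psi$. So the term with $\A$ is at most
$$-\frac{3\lambda}4\int|\nabla(\psi v)|^2+C\int|\nabla\psi|^2|v|^2.$$
By Hardy's inequality $\int|f|^2|\xi|^{-2}\le4\int|\nabla f|^2$, the term with $\cal R$ is at most
$$3C_1\gamma\int|\nabla(\psi v)|^2+C_1\gamma\int|\nabla\psi|^2|v|^2.$$
We now fix $\gamma\le\delta_1/2$ with $3C_1\gamma\le\lambda/4$. Integrating by parts, we see that the term with $b$ equals
$$-b(d-2)\int\frac{\psi^2\Phi(v)}{|\xi|^2}+b\int\frac{\xi\cdot\nabla\psi^2}{|\xi|^2}\big(v\cdot\Phi'(v)-\Phi(v)\big).$$
Here $\Phi\ge0$, $v\cdot\Phi'(v)-\Phi(v)=\frac12(|v|\wedge\delta_2)^2$, and $\xi\cdot\nabla\psi^2=-2\psi|\xi||\nabla\psi|$. Thus,
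\begin{align}
\frac d{ds}\int\psi^2|v|^2+\lambda\int|\nabla(\psi v)|^2&\le C_2\int|\nabla\psi|^2|v|^2-2b\int\frac{\psi|\nabla\psi|}{|\xi|}(|v|\wedge\delta_2)^2\notag\\
&\quad+2\int\psi|\partial_s\psi||v|^2,\label{energy}
\end{align}
where $C_2$ does not depend on $b$. We fix $b:=C_2d$.

First, let $\psi$ be a cutoff function equal to $1$ on $Q_{3/4}$. Then \eqref{energy} bounds $\sup_s\int|\psi v|^2$ and $\iint|\nabla(\psi v)|^2$ by $CD(u)$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{higher}
\int_{Q_{3/4}}|v|^{2+4/d}\le CD(u)^{1+2/d}.
\end{equation}

Next, let $\theta\in(0,1/2]$ and
$$\psi:=(|\xi|\vee\theta)^{-d}\,\vartheta^d,\qquad\vartheta:=\vartheta_1(s)\vartheta_2(|\xi|).$$
Here $0\le\vartheta\le1$ is a fixed smooth cutoff function, non-increasing in $|\xi|$, equal to $1$ on $Q_{1/2}$ and to $0$ on $Q_1\setminus Q_{3/4}$. With constants $C$ independent of $\theta$, we have
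$$|\nabla\psi|^2\le2d^2\frac{\psi^2}{|\xi|^2}\mathbf 1_{\{|\xi|>\theta\}}+C,\qquad
\frac{\psi|\nabla\psi|}{|\xi|}\ge d\,\frac{\psi^2}{|\xi|^2}\mathbf 1_{\{|\xi|>\theta\}}.$$
By the choice of $b$, the singular contributions to the first two terms on the right of \eqref{energy} cancel wherever $|v|\le\delta_2$. So these two terms together are at most
$$C\int|v|^2+C_\theta\int\mathbf 1_{Q_{3/4}}|v|^{2+4/d}.$$
Young's inequality gives
$$2\psi|\partial_s\psi|\le C(|\xi|\vee\theta)^{-2d}\vartheta^{2d-1}\le\frac\lambda4\,\frac{\psi^2}{|\xi|^2}+C(|\xi|\vee\theta)^{-2d}|\xi|^{4d-2}\le\frac\lambda4\,\frac{\psi^2}{|\xi|^2}+C.$$
By Hardy's inequality, the singular part of this bound is absorbed by the left side of \eqref{energy}. Integrating in $s$ and using \eqref{higher}, we get
$$\sup_s\int\psi^2|v|^2\le CD(u)+C_\theta D(u)^{1+2/d}.$$
Since $\psi=\theta^{-d}$ on $Q_\theta$ and $U$ is homogeneous of degree zero, this yields
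$$D(u^{1/\theta})\le C\theta^dD(u)+C_\theta D(u)^{1+2/d}.$$
It remains to take $K=1/\theta$ so large that $C\theta^d\le1/4$, and then $\eps$ sufficiently small.\qed

From now on, $\gamma$, $b$, $K$, and $\eps$ are fixed.

\section{Scaling limits of the color dynamics}\label{s4}

We first realize the matrices $a_{\alpha\beta}$ by jumps. The following lemma is a version of a result of Motzkin and Wasow \cite{MW}.

\begin{lem}\label{mw}
There exist a finite set $Z\subset\Z^d\setminus\{0\}$, containing the coordinate vectors and no two opposite vectors, and continuous functions $\kappa^z_{\alpha\beta}=\kappa^z_{\beta\alpha}>0$ on $\Sp\times\Delta$ such that $a_{\alpha\beta}=\sum_{z\in Z}\kappa^z_{\alpha\beta}\,z\otimes z$.
\end{lem}

\proof The matrices $z\otimes z$, $z\in\Z^d$, generate a convex cone which is dense in the cone of non-negative definite matrices. So each positive definite matrix is interior to the cone generated by finitely many of them, and near it the coefficients can be chosen affine and non-negative. Take a compact neighborhood of the values of the $a_{\alpha\beta}$ within the positive definite matrices. A partition of unity gives a finite set $Z$ and continuous non-negative coefficients on this neighborhood. We add the coordinate vectors to $Z$. To make all coefficients strictly positive, we decompose $a_{\alpha\beta}-\eps'\sum_{z\in Z}z\otimes z$ with a small $\eps'>0$.\qed

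Consider $M$ layers with spin set $\{1,\dots,q\}$. We call their spins colors and denote them by $\eta_{x,i}$. The empirical color distribution over $x$ is
$$\rho_x:=\frac1M\sum_{i=1}^M\mathbf e_{\eta_{x,i}}\in\Delta,$$
where $\mathbf e_1,\dots,\mathbf e_q$ is the standard basis of $\R^q$. We put $\bar\rho_{x,z}:=(\rho_x+\rho_{x+z})/2$. For $z\in Z$ and $1\le i,i'\le M$, we join $(x,i)$ and $(x+z,i')$ by an edge $e$. Given a direction field $\omega$, the rate of this edge is
\begin{equation}\label{rate}
c_e(t,\eta):=\frac1M\,\kappa^z_{\alpha\beta}\big(\omega(t,x),\bar\rho_{x,z}\big),\qquad\alpha=\eta_{x,i},\quad\beta=\eta_{x+z,i'},
\end{equation}
with $\kappa^z_{\alpha\alpha}:=1$. Then $c_e(t,\eta^e)=c_e(t,\eta)$ and $1/(CM)\le c_e\le C/M$. Throughout this section, constants $C$ do not depend on $M$, on $\omega$, or on the scale.

Let $\nu$ be the product measure with $\nu(\eta_{x,i}=\alpha)=U_\alpha(x)>0$. We denote by $\PP=\PP^\omega$ the law of the process with rates \eqref{rate} started from $\nu$, and by $L_t$ its generator.

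Define $q\times q$ matrices $F^z(\omega,u)$ by $(F^zv)_\alpha:=\sum_\beta\kappa^z_{\alpha\beta}(u_\beta v_\alpha-u_\alpha v_\beta)$. For finitely supported $\varphi_x\in\R^q$, summation over $i$ and $i'$ gives
\begin{align}
L_t\sum_x\varphi_x\cdot\rho_x&=\sum_{x,z}\sum_{\alpha,\beta}(\varphi^\alpha_{x+z}-\varphi^\alpha_x)\,\kappa^z_{\alpha\beta}\,(\rho_x^\alpha\rho_{x+z}^\beta-\rho_x^\beta\rho_{x+z}^\alpha)\notag\\
&=-\sum_{x,z}(\varphi_{x+z}-\varphi_x)\cdot F^z(\omega(t,x),\bar\rho_{x,z})(\rho_{x+z}-\rho_x).\label{current}
\end{align}
With $\partial_z:=z\cdot\nabla$, Lemma~\ref{mw} gives $\sum_z\partial_z\varphi\cdot F^z\partial_zu=\nabla\varphi:\A\nabla u$. So \eqref{current} is a discrete form of \eqref{pde}.

\subsection{A local entropy estimate}

\begin{lem}\label{key}
Let $r\in\N$ and $0\le t_1<t_2\le t_1+r^2$. For each edge $e$ with both ends over the box $\|x\|\le2r$, let $g_e(t,\eta)$ be a bounded measurable function which depends only on $t$ and the colors over this box, and which satisfies $g_e(t,\eta^e)=-g_e(t,\eta)$. Set
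$$X:=\frac1{M^2}\int_{t_1}^{t_2}\sum_eg_e(t,\eta(t))\,dt,\qquad V:=\frac1{M^2}\int_{t_1}^{t_2}\sum_eg_e(t,\eta(t))^2\,dt.$$
Then, for each event $\B$ of positive probability,
\begin{equation}\label{keyest}
\EE\big[|X|\,\big|\,\B\big]\le C\Big(r^d+\log\frac1{\PP(\B)}\Big)^{1/2}\,\EE[V\mid\B]^{1/2}.
\end{equation}
\end{lem}

\proof Let $\QQ$ be a probability measure whose density with respect to $\PP$ is bounded and bounded away from zero. Let $\cal H$ be its relative entropy. We put
$$R:=\max_{z\in Z}\|z\|,\qquad\Lambda_k:=\{\|x\|\le kR\},\qquad N:=4r.$$
Let $f_k=f_{k,t}$ be the density, with respect to the uniform measure $\pi$, of the $\QQ$-law of the colors over $\Lambda_k$ at time $t$. On $[t_1,t_2]$, these densities are Lipschitz in $t$ and bounded away from zero. This holds because $\nu$ has full support, the rates are bounded, and $\QQ$ is comparable to $\PP$.

Set $W_k:=\frac14(1-k/N)_+^2$, $w_k:=W_k-W_{k+1}$, and $G_t:=\prod_{k<N}f_{k,t}^{\,w_k}$. The random variable
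$$\frac{G_{t_2}(\eta(t_2))}{G_{t_1}(\eta(t_1))}\exp\Big[-\int_{t_1}^{t_2}\frac{\partial_tG_t+L_tG_t}{G_t}(\eta(t))\,dt\Big]$$
has $\PP$-expectation $1$. By the entropy inequality, the $\QQ$-expectation of its logarithm is at most $\cal H$. We have $\EE_\QQ\,\partial_t\log f_k=0$ for a.e.\ $t$. Also, $\EE_\QQ\log G_t$ is a weighted sum of relative entropies with respect to $\pi$, so it lies in $[0,CMr^d]$. Therefore,
\begin{equation}\label{dv}
-\int_{t_1}^{t_2}\sum_e\EE_\QQ\Big[c_e\Big(\frac{G^e}G-1\Big)\Big]dt\le{\cal H}+CMr^d,
\end{equation}
where $G^e(\eta):=G(\eta^e)$.

Fix an edge $e$, and let $k\ge1$ be the first index such that both its ends lie over $\Lambda_k$. Then neither end lies over $\Lambda_{k-2}$, so only edges with $k\le N$ contribute to \eqref{dv}. For $l\ge k$, put
$$I_{e,l}:=\int c_e\big(\sqrt{f_l^e}-\sqrt{f_l}\,\big)^2d\pi.$$
Since $c_e$ only depends on the colors over $\Lambda_k$, convexity shows that $I_{e,l}$ is non-decreasing in $l$. Moreover, $I_{e,l}\le C/M$. Let $\ell:=\log(f_{k-1}^e/f_{k-1})$ and $\tau:=2w_{k-1}\le1/4$. The weighted inequality between the arithmetic and geometric means gives
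\begin{equation}\label{amgm}
\frac{G^e}G-1\le\sum_{l\ge k}2w_l\Big(\sqrt{f_l^e/f_l}-1\Big)+\frac12\big(e^{\tau\ell}-1\big).
\end{equation}
By the symmetry of $c_e$, we have $\EE_\QQ[c_e(\sqrt{f_l^e/f_l}-1)]=-I_{e,l}/2$.

We turn to the last term in \eqref{amgm}. The exchange $e$ alters at most one color over $\Lambda_{k-1}$. Summing over the possible new values of this color, we get $\EE_\QQ e^\ell\le q$. The function $\ell$ changes sign under the exchange, so that
$$\EE_\QQ\big[c_e(e^{\tau\ell}-1)\big]=\int_{\{\ell>0\}}c_e\Big[f_k\,(e^{\tau\ell}+e^{-\tau\ell}-2)+(f_k-f_k^e)(1-e^{-\tau\ell})\Big]d\pi.$$
On $\{\ell>0\}$, we use the bounds
$$e^{\tau\ell}+e^{-\tau\ell}-2\le C\tau^2e^\ell,\qquad0\le1-e^{-\tau\ell}\le C\tau e^{\ell/2},\qquad f_k-f_k^e\le2\sqrt{f_k}\,\big|\sqrt{f_k}-\sqrt{f_k^e}\big|.$$
Together with the Cauchy inequality and $\tau\le2\sqrt{W_k}/N+1/N^2$, they give
$$\EE_\QQ\big[c_e(e^{\tau\ell}-1)\big]\le\frac{C\tau^2}M+C\tau\sqrt{\frac{I_{e,k}}M}\le W_kI_{e,k}+\frac C{MN^2}.$$
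Since $W_kI_{e,k}\le\sum_{l\ge k}w_lI_{e,l}$, we conclude that
$$\EE_\QQ\Big[c_e\Big(\frac{G^e}G-1\Big)\Big]\le-\frac12\sum_{l\ge k}w_lI_{e,l}+\frac C{MN^2}.$$
There are at most $CM^2N^d$ contributing edges, and $W_{2r}=1/16$. Hence \eqref{dv} implies
\begin{equation}\label{fisher}
\int_{t_1}^{t_2}\sum_{e\text{ over }\Lambda_{2r}}I_{e,2r}\,dt\le C({\cal H}+Mr^d).
\end{equation}

By the antisymmetry of $g_e$ and the bound $c_e\ge1/(CM)$,
$$|\EE_\QQ g_e|=\frac12\Big|\int g_e(f_{2r}-f_{2r}^e)\,d\pi\Big|\le\big(\EE_\QQ g_e^2\big)^{1/2}\big(CMI_{e,2r}\big)^{1/2}.$$
So \eqref{fisher} yields $|\EE_\QQ X|\le C(r^d+{\cal H})^{1/2}(\EE_\QQ V)^{1/2}$. We take $\QQ=(1-\eps')\PP(\cdot\mid\B)+\eps'\PP$, for which ${\cal H}\le\log(1/\PP(\B))$, and let $\eps'\to0$. This gives \eqref{keyest} with $|\EE[X\mid\B]|$ on the left.

Finally, we apply this bound to the events $\B\cap\{\pm X>0\}$ and multiply by their conditional probabilities $p_\pm$ given $\B$. Adding the results and using $p_\pm\log(1/p_\pm)\le1$, we obtain \eqref{keyest}.\qed

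We shall use Lemma~\ref{key} as follows. Let $\PP(\B)\ge r^{-2}$. Let $h_{x,z}(t,\eta)\in\R^q$ be bounded, depend only on $t$ and the colors over the box $\|x\|\le2r$, and vanish unless $x$ and $x+z$ lie in this box. Put
$$Y:=\int_{t_1}^{t_2}\sum_{x,z}h_{x,z}\cdot(\rho_{x+z}-\rho_x)\,dt.$$
Note that $\rho_{x+z}-\rho_x=M^{-2}\sum_{i,i'}(\mathbf e_{\eta_{x+z,i'}}-\mathbf e_{\eta_{x,i}})$, and that each summand is antisymmetric under the corresponding exchange. If each $h_{x,z}$ is unchanged by the exchanges between $x$ and $x+z$, we therefore have
\begin{equation}\label{use1}
\EE\big[|Y|\,\big|\,\B\big]\le Cr^{d/2}\,\EE\Big[\int_{t_1}^{t_2}\sum_{x,z}|h_{x,z}|^2dt\,\Big|\,\B\Big]^{1/2}.
\end{equation}
If instead these exchanges change $h_{x,z}$ by at most $C/M$, we replace it on the edge $e$ by $(h_{x,z}+h_{x,z}^e)/2$ and get
\begin{equation}\label{use2}
\EE\big[|Y|\,\big|\,\B\big]\le Cr^{d+1}\sup|h_{x,z}|+Cr^{d+2}/M.
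\end{equation}

\subsection{Conditioned limits}

For $r\in\N$, $t\ge0$, $s\in[-1,0]$, and $\xi\in\R^d$, we define the rescaled profile
$$\rho^{r,t}(s,\xi):=\begin{cases}\rho_{[r\xi]}(t+r^2s),&t+r^2s\ge0,\\ U(\xi),&t+r^2s<0.\end{cases}$$

\begin{lem}\label{limit}
Let $M_n\to\infty$, $r_n\to\infty$, $\delta_n\to0$, and $t_n\ge0$. Let $\omega_n$ be direction fields which are $\delta_n$-accurate at $(r_n,t_n)$, and let $\PP_n$ be the corresponding laws with $M_n$ layers. Let $\B_n$ be events with $\PP_n(\B_n)\ge1/r_n$. Then there exist a weak solution $u$ of \eqref{pde} and events $\B_n'\subset\B_n$ of positive probability such that, along a subsequence,
$$\EE_n\Big[\int_{Q_1}|\rho^{r_n,t_n}-u|^2\,\Big|\,\B_n'\Big]\to0.$$
\end{lem}

\proof We write $r$, $M$, $\rho^n$ for $r_n$, $M_n$, $\rho^{r_n,t_n}$. We may assume that $s_n:=(-t_n/r^2)\vee(-1)$ converges to some $s_*\in[-1,0]$.

{\it Step 1: a deterministic weak limit.} The $\Delta$-valued functions in $L^2(Q_1)$ form a compact metric space in the weak topology. Along a subsequence, the laws of $\rho^n$ given $\B_n$ converge. Let $u$ be a point in the support of the limit. We intersect $\B_n$ with the event that $\rho^n$ lies in a ball about $u$ whose radius tends to zero sufficiently slowly. This gives events $\B_n'$ with $\PP_n(\B_n')\ge r^{-2}$, on which $\rho^n\to u$ weakly. Clearly, $u=U$ for $s<s_*$. Below, $\EE'$ denotes expectation given $\B_n'$.

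{\it Step 2: strong convergence.} We begin with a two-block estimate, cf.\ \cite{GPV}. Let $z$ be a coordinate vector, $1\le l\le r/2$, and
$$\phi_x:=(\rho_{x+lz}-\rho_x)\,\mathbf 1_{\{\|x\|\le3r/2\}}.$$
Telescoping along the direction $z$, we get
$$\sum_x|\phi_x|^2=\sum_xh_{x,z}\cdot(\rho_{x+z}-\rho_x),\qquad h_{x,z}:=\sum_{k=0}^{l-1}\phi_{x-kz}.$$
Here $|h_{x,z}|\le2l$. Each of $\rho_x$ and $\rho_{x+z}$ occurs at most once in $h_{x,z}$, so \eqref{use2} applies. Composing shifts in the coordinate directions, we obtain, for $\xi'\in\R^d$ with $|\xi'|\le1/4$,
\begin{equation}\label{space}
\EE'\int_{s_n}^0\int_{B_1}|\rho^n(s,\xi+\xi')-\rho^n(s,\xi)|^2\,d\xi\,ds\le C\big(|\xi'|+1/r+1/M\big).
\end{equation}

Next, let $\varphi$ be a smooth $\R^q$-valued function on $[-1,0]\times B_1$ with compact support in the space variable. Let $\varphi_x$ be its average over the cube $r^{-1}(x+[0,1)^d)$, and let $\la\cdot,\cdot\ra$ be the scalar product in $L^2(B_1)$. By Dynkin's formula and \eqref{current}, for $s_n\le s<s'\le0$,
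\begin{align}
\la\rho^n,\varphi\ra\Big|_s^{s'}&=\int_s^{s'}\la\rho^n,\partial_s\varphi\ra-r^{-d}\int_{t_n+r^2s}^{t_n+r^2s'}\sum_{x,z}h^n_{x,z}\cdot(\rho_{x+z}-\rho_x)\,dt+{\cal M}_n,\label{dynkin}\\
h^n_{x,z}&:=F^z(\omega_n(t,x),\bar\rho_{x,z})^{\rm T}(\varphi_{x+z}-\varphi_x).\notag
\end{align}
Here ${\cal M}_n$ is a martingale increment. Its jumps have size $O(M^{-1}r^{-d-1})$ and total rate $O(Mr^d)$, over a time of at most $r^2$. Hence $\EE_n{\cal M}_n^2=O(r^{-d})$ and $\EE'{\cal M}_n^2=O(r^{2-d})\to0$.

The function $h^n_{x,z}$ is $O(1/r)$, and it depends on the colors only through $\rho_x+\rho_{x+z}$. So \eqref{use1} applies to it. For $\varphi$ independent of time, we get
\begin{equation}\label{time}
\EE'\big|\la\rho^n(s')-\rho^n(s),\varphi\ra\big|\le C_\varphi\sqrt{s'-s}+o(1),
\end{equation}
uniformly in $s_n\le s<s'\le0$.

Now mollify $\rho^n$ in space at scale $\theta$, and then average it in time at scale $\theta'$. Recall that $\rho^n=U$ for $s<s_n$. By \eqref{space} and \eqref{time}, on each compact subset of $Q_1$ the expected squared $L^2$-error is at most $C\theta+C_\theta\sqrt{\theta'}+o(1)$. By Step~1, the smoothed profiles converge strongly to the correspondingly smoothed $u$. Letting $\theta'\to0$ and then $\theta\to0$, and using the boundedness of the profiles, we get $\EE'\int_{Q_1}|\rho^n-u|^2\to0$.

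{\it Step 3: the equation.} Let $Q^+:=Q_1\cap\{s>s_*\}$, $z\in Z$, and $h\in C_0^\infty(Q^+;\R^q)$. Put $\tilde h_x(t):=r^{-1}h(s,x/r)$, where $t=t_n+r^2s$. Summation by parts shows that
\begin{equation}\label{sbp}
r^{-d}\int\sum_x\tilde h_x\cdot(\rho_{x+z}-\rho_x)\,dt\to-\int_{Q^+}\partial_zh\cdot u
\end{equation}
in $\EE'$-mean. By \eqref{use1}, the limit is at most $C\|h\|_{L^2}$ in absolute value. Hence $\nabla u\in L^2(Q^+)$, and so $\nabla u\in L^2(Q_1)$.

Let $\varphi\in C_0^\infty(Q_1;\R^q)$. By Step~2, the accuracy of $\omega_n$, and the continuity of $F^z$, the rescaled functions $rh^n_{[r\xi],z}$ converge in mean square on $Q^+$ to $F^z(\hat\xi,u)^{\rm T}\partial_z\varphi$. We approximate this limit in $L^2$ by a function $h$ as above. We then apply \eqref{use1} to the difference $h^n_{x,z}-\tilde h_x$, and \eqref{sbp} to $\tilde h$. It follows that the second integral in \eqref{dynkin}, taken with $s=s_n$, $s'=0$ and including the factor $r^{-d}$, converges in $\EE'$-mean to
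$$\sum_z\int_{Q^+}\partial_z\varphi\cdot F^z(\hat\xi,u)\,\partial_zu=\int_{Q^+}\nabla\varphi:\A(\hat\xi,u)\nabla u.$$

If $s_*=-1$, then $\varphi(s_n)=0$ for large $n$. If $s_*>-1$, then for large $n$ the profile $\rho^n(s_n)$ is the initial one. In this case, $\la\rho^n(s_n),\varphi(s_n)\ra$ has variance $O(r^{-d})$ under $\nu$, so it converges in $\EE'$-mean to $\la U,\varphi(s_*)\ra$. In both cases, \eqref{dynkin} gives
$$\int_{Q^+}\big(u\cdot\partial_s\varphi-\nabla\varphi:\A(\hat\xi,u)\nabla u\big)=-\la U,\varphi(s_*)\ra.$$
On $Q_1\setminus Q^+$ the function $u$ equals the stationary solution $U$, so the same integral over this set equals $\la U,\varphi(s_*)\ra$. Thus, $u$ is a weak solution.\qed

We can now pass the stability of $U$ to the particle system. The argument is of the compactness type familiar from homogenization \cite{AL}.

\begin{prop}\label{step}
There exist $M,r_0\in\N$ and $\delta>0$ with the following property. If $r\ge r_0$, $t\ge0$, and the direction field $\omega$ is $\delta$-accurate at $(r,t)$, then
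$$\PP^\omega\Big(D(\rho^{r,t})\le\eps<D\big((\rho^{r,t})^K\big)\Big)\le\frac1r.$$
\end{prop}

\proof Otherwise, for each $n$ the statement fails with $M=r_0=n$ and $\delta=1/n$, for some $r_n\ge n$, $t_n$, and $\omega_n$. We apply Lemma~\ref{limit} to the corresponding events. It gives a weak solution $u$ with $D(u)\le\eps\le D(u^K)$, which contradicts Proposition~\ref{stab}.\qed

\section{Existence results}\label{s5}

We fix $M$, $r_0$, and $\delta$ as in Proposition~\ref{step}. For this $\delta$, we take the $m$ Ising layers from Lemma~\ref{ising}. On the $m+M$ layers together, we define a dynamics of the configurations $\zeta=(\sigma,\eta)$ as follows.

\begin{itemize}
\item The Ising spins are exchanged as in Lemma~\ref{ising}, regardless of the colors.
\item The colors are exchanged with the rates \eqref{rate}, where $\omega(t,x)$ is replaced by $\Omega(\sigma_x)$.
\end{itemize}

The Hamiltonian is that of Lemma~\ref{ising}, so the colors do not enter it. The rate of a color edge is unchanged by the exchange along this edge. Hence (P), (F), and (B) hold. We stress that the rates no longer refer to any distinguished point of $\Z^d$.

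Let $\mu_0:=\mu_{\rm I}\otimes\nu$ and $\mu_t:=\mu_0P_t$. For $r\in\N$, we define the cylinder function
$$\Psi_r(\eta):=\frac1{|B_1|}\int_{B_1}\big|\rho_{[r\xi]}-U(\xi)\big|^2\,d\xi.$$
Everything is now in place for our main result.

\begin{theorem}\label{main}
Let $d\ge3$, and consider the reversible Kawasaki dynamics defined above.

\noindent{\rm 1)} There exists $C<\infty$ such that, for all $r\in\N$ and $t\ge r^2$,
\begin{equation}\label{profile}
\frac1{r^2}\int_{t-r^2}^t\int_\Sigma\Psi_r\,d\mu_{t'}\,dt'\le\frac{\gamma^2}2+\frac Cr.
\end{equation}

\noindent{\rm 2)} Each weak limit point $\mu$ of $T^{-1}\int_0^T\mu_t\,dt$ as $T\to\infty$ is invariant and is not symmetrizing. In particular, the dynamics has an invariant probability measure which is not a canonical Gibbs measure.

\noindent{\rm 3)} No weak limit point of $\mu_t$ as $t\to\infty$ is symmetrizing.
\end{theorem}

\proof 1) We construct the process from independent Poisson clocks. The Ising part evolves autonomously. Given its whole trajectory, the colors have the law $\PP^\omega$ with $\omega(t,x)=\Omega(\sigma_x(t))$.

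Fix $r\ge r_0$ and $t\ge r^2$, and put $r_k:=K^kr$ and $D_k:=D(\rho^{r_k,t})$. Since $U$ is homogeneous of degree zero, $(\rho^{r_k,t})^K=\rho^{r_{k-1},t}$. By Lemma~\ref{ising} and Proposition~\ref{step}, the event $\{D_k\le\eps<D_{k-1}\}$ has probability at most $C/r_k$ for each $k\ge1$.

The profile $\rho^{r_k,t}$ equals $U$ for $s<-t/r_k^2$, and the squared diameter of $\Delta$ is $2$. Hence $D_k\le2t/r_k^2\le\eps$ for all large $k$. So, if $D_0>\eps$, one of the above events must occur. The probability that $D_0>\eps$ is therefore at most $\sum_{k\ge1}C/r_k\le C/r$, uniformly in $t$. The left side of \eqref{profile} is the expectation of $D_0$. Since $D_0\le2$ and $\eps<\gamma^2/2$, we obtain \eqref{profile}. The values $r<r_0$ are covered by enlarging $C$.

2) Limit points exist because $\Sigma$ is compact, and they are invariant because the semigroup is Feller. By \eqref{profile}, each of them satisfies
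\begin{equation}\label{upper}
\int\Psi_r\,d\mu\le\frac{\gamma^2}2+\frac Cr,\qquad r\in\N.
\end{equation}
Suppose that $\mu$ is symmetrizing. By Lemma~\ref{exch}, it is invariant under all color exchanges. The color edges form a connected graph, so $\bar u:=\int\rho_x\,d\mu$ does not depend on $x$. The mean of $U$ over $B_1$ is $o$. By Jensen's inequality,
$$\int\Psi_r\,d\mu\ge\frac1{|B_1|}\int_{B_1}|\bar u-U|^2\,d\xi=|\bar u-o|^2+\gamma^2\ge\gamma^2.$$
For large $r$, this contradicts \eqref{upper}.

3) Suppose that $\mu_{t_n}\to\mu$, where $t_n\to\infty$ and $\mu$ is symmetrizing. Then $\mu$ is invariant, so the Feller property gives $\mu_{t_n+t}\to\mu$ for each $t\ge0$. Applying \eqref{profile} on the intervals $[t_n,t_n+r^2]$, we get \eqref{upper} for $\mu$. As we have just seen, this is impossible.\qed

\begin{rem}{\rm
The proof gives \eqref{upper} with $\eps$ in place of $\gamma^2/2$, and $\eps$ in Proposition~\ref{stab} may be taken as small as we wish, at the price of more layers. So, for any prescribed accuracy, there is a dynamics with an invariant measure whose color densities follow the profile $U$ to this accuracy on all large scales. These measures are not translation invariant, in agreement with \cite{Ge}.
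}\end{rem}

\begin{rem}{\rm
The Ising layers serve only to make the rates translation invariant. Suppose we omit them and use the fixed field $\omega(t,x)=\hat x$, with an arbitrary value at $x=0$. The same proof then applies to an exchange dynamics of $d+1$ colors with zero Hamiltonian and with spatially inhomogeneous symmetric rates, bounded and bounded away from zero. It shows that such a dynamics can have an invariant measure which is not exchangeable.
}\end{rem}

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, {\it Comm. Pure Appl. Math.} {\bf 40} (1987), 803--847.

\bibitem{BE} A. Bakhta and V. Ehrlacher, Cross-diffusion systems with non-zero flux and moving boundary conditions, {\it ESAIM Math. Model. Numer. Anal.} {\bf 52} (2018), 1385--1415.

\bibitem{DG} E. De Giorgi, Un esempio di estremali discontinue per un problema variazionale di tipo ellittico, {\it Boll. Un. Mat. Ital.} (4) {\bf 1} (1968), 135--137.

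\bibitem{F82} J. Fritz, Stationary measures of stochastic gradient systems, infinite lattice models, {\it Z. Wahrsch. Verw. Gebiete} {\bf 59} (1982), 479--490.

\bibitem{F90} J. Fritz, On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan, {\it Comm. Math. Phys.} {\bf 133} (1990), 331--352.

\bibitem{Ge} H.-O. Georgii, {\it Canonical Gibbs Measures}, Lecture Notes in Math. 760, Springer, 1979.

\bibitem{GM} E. Giusti and M. Miranda, Un esempio di soluzioni discontinue per un problema di minimo relativo ad un integrale regolare del calcolo delle variazioni, {\it Boll. Un. Mat. Ital.} (4) {\bf 1} (1968), 219--226.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, {\it Comm. Math. Phys.} {\bf 118} (1988), 31--59.

\bibitem{H} R. Holley, Free energy in a Markovian model of a lattice spin system, {\it Comm. Math. Phys.} {\bf 23} (1971), 87--99.

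\bibitem{HS} R. A. Holley and D. W. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, {\it Comm. Math. Phys.} {\bf 55} (1977), 37--45.

\bibitem{JK} B. Jahnel and J. K\"oppl, On the long-time behaviour of reversible interacting particle systems in one and two dimensions, arXiv:2303.10640.

\bibitem{KLR} Yu. Kondratiev, E. Lytvynov, and M. R\"ockner, Equilibrium Kawasaki dynamics of continuous particle systems, arXiv:math/0503042.

\bibitem{Li} T. M. Liggett, {\it Interacting Particle Systems}, Springer, 1985.

\bibitem{MW} T. S. Motzkin and W. Wasow, On the approximation of linear elliptic differential equations by difference equations with positive coefficients, {\it J. Math. and Phys.} {\bf 31} (1953), 253--259.

\bibitem{So} J. Sou\v cek, Singular solutions to linear elliptic systems, {\it Comment. Math. Univ. Carolin.} {\bf 25} (1984), 273--281.

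\bibitem{V} P. Vanheuverzwijn, A note on the stochastic lattice gas model, {\it J. Phys. A} {\bf 14} (1981), 1149--1158.

\bibitem{W} W. Whiteley, Some matroids from discrete applied geometry, {\it Contemp. Math.} {\bf 197} (1996), 171--311.

\end{thebibliography}
\end{document}
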